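\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\numberwithin{equation}{section}

\begin{document}

\title{On intersections of Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue for rational functions of Furstenberg's intersection
conjecture. Apart from explicit algebraic exceptions, hyperbolic sets $X,Y$ of
two rational functions satisfy
$\dim(h(X)\cap Y)\le\max\{0,\dim X+\dim Y-2\}$ for every $C^1$
diffeomorphism $h$.
\end{abstract}

\maketitle

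\section{Introduction}

A {\it hyperbolic set} of a rational function $f$ is a non-empty compact set $X$
such that $f(X)\subset X$ and some iterate of $f$ has spherical derivative
greater than $1$ on $X$. The Julia set of a hyperbolic function is an example.
So is the attractor of a holomorphic iterated function system (IFS) whose maps
are inverse branches of $f$.

This paper asks how large the common part of two such sets can be.

The case when the two sets coincide has a long history. Levin \cite{Le1} proved
a finiteness theorem for local symmetries of a Julia set, and Levin and Przytycki
\cite{LP} used it to derive functional equations between functions with a common
Julia set. Dujardin, Favre and Gauthier \cite{DFG} and Ji and Xie \cite{JX}
treated Julia sets which are only locally isomorphic, and Levin \cite{Le2}
treated holomorphic IFS with a common attractor. All these results start from
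sets which agree on an open set.

A much weaker hypothesis should suffice. Two plane sets in general position meet
in dimension at most $\max\{0,\dim X+\dim Y-2\}$, and one expects any excess to
have an algebraic cause. For $\times p$ and $\times q$ invariant subsets of the
circle, the corresponding statement is Furstenberg's intersection conjecture
\cite{Fu}, proved by Shmerkin \cite{Sh} and Wu \cite{Wu1}, see also \cite{Au}.
For subsequent work on slices and embeddings of self-similar sets see \cite{CS},
\cite{AHW}, \cite{SU}. These papers deal with sets defined by affine maps. We know
of no published bound of this kind for Julia sets.

Our main result, Theorem \ref{t-main}, says that
\begin{equation}\label{e-main}
\dim(h(X)\cap Y)\le\max\{0,\ \dim X+\dim Y-2\}
\end{equation}
for all hyperbolic sets $X,Y$ of non-exceptional functions $f,g$ and {\it all}
$C^1$ diffeomorphisms $h$, with two provisos. The function $f$ must not be linked
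by an algebraic correspondence to $g$ or to its complex conjugate $\bar g$, and
at least one of $f,g$ must not be linked to its own conjugate. The bound is sharp
and neither proviso can be omitted. No arithmetic or genericity condition is
imposed.

Corollary \ref{c-equiv} shows that two hyperbolic Julia sets which are not of
real type either are locally isomorphic or obey \eqref{e-main} in every position.
Corollary \ref{c-curve} bounds the intersection of such a set with an arbitrary
smooth curve. Corollary \ref{c-quad} makes the provisos explicit for quadratic
polynomials.

The proof studies slices of $X\times Y$ by real subspaces of $\C^2$. The key
Lemma \ref{l-key} says that a slice of positive dimension $s$ produces a slice of
dimension at least $s+1$ by a subspace with one more dimension. We apply it twice.
To prove the lemma we push a slice forward by the dynamics and compare two images
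which are tangent at a point. If the images differ, an entropy argument gives the
extra dimension. If they always agree, then Poincar\'e functions of $f$ and of one
of $g,\bar g,\bar f$ have a common transcendental or algebraic structure, and
this forces a correspondence (Proposition \ref{p-factor}).

Several ideas are borrowed. Passing from a slice to a stationary process goes back
to \cite{Fu}. The comparison of two close directions in Lemma \ref{l-two} is
modelled on Wu \cite{Wu2}, and its conclusion on Hochman's inverse theorem
\cite{Ho}; we give a direct proof. Our charts parametrize leaves of the
Lyubich--Minsky lamination \cite{LM}. Proposition \ref{p-factor} is a
non-autonomous counterpart of arguments of Inou \cite{In} and Eremenko \cite{Er}.

\

{\bf Notations.}
\begin{itemize}
\item Rational functions have degree at least $2$. We write $J_f$ for the Julia
set, $\mu_f$ for the measure of maximal entropy, and
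$\bar f(z)=\overline{f(\bar z)}$.
\item $\mu\propto\nu$ means that the measures differ by a positive factor.
\item $\dim$ is the Hausdorff dimension and $\dim_A$ is the Assouad dimension,
which dominates the Hausdorff and upper box dimensions.
\item Subspaces of $\C^2=\R^4$ are real linear subspaces.
\item $[\xi]_m$ is the dyadic cube of side $2^{-m}$ containing $\xi$.
\item $H$ and $I$ are Shannon entropy and mutual information, in base $2$.
\item A variable $\beta$ {\it nearly determines} a variable $\alpha$ if $\alpha$
takes boundedly many values once $\beta$ is given. Then $H(\alpha|\beta)=O(1)$.
\end{itemize}

\section{Local symmetries and related functions}

\begin{definition}
A rational function is {\it exceptional} if it is a Latt\`es map or is conjugate
to $z^{\pm d}$ or to a Chebyshev polynomial up to sign. Functions $f,g$ are
{\it related} if, for some $a,b\ge1$, the map $(f^a,g^b)$ of $\PP\times\PP$ has
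a preperiodic irreducible algebraic curve which is not a horizontal or vertical
line.
\end{definition}

These notions are not affected by iteration or by M\"obius conjugation. Related
functions have multiplicatively dependent degrees. Recall that $\mu_f$ has
continuous local potentials, its support $J_f$ is perfect, and
$f^*\mu_f=(\deg f)\mu_f$. We use two rigidity theorems.

\begin{theorem}[{\cite[Theorem 1]{Le1}}]\label{t-levin}
Let $f$ be non-exceptional. Let $\sigma_k$ be holomorphic maps on a disk meeting
$J_f$ such that $\sigma_k^*\mu_f\propto\mu_f$ and $\sigma_k\to{\rm id}$. Then
$\sigma_k={\rm id}$ for all large $k$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.7]{JX}}]\label{t-jx}
Let $f$ be non-exceptional. If a univalent map $\sigma$ satisfies
$\sigma^*\mu_g\propto\mu_f$ on a disk meeting $J_f$, then $f$ and $g$ are related.
\end{theorem}

\section{Hyperbolic sets with a large intersection: preliminaries and main results}

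\subsection{Charts and histories}\label{ss-charts}
Let $X,Y$ be hyperbolic sets of $f,g$. After conjugating and passing to iterates,
we may assume that $X,Y\subset\C$ and
$$2\le|f'|\le\Lambda \mbox{ on } X,\qquad 2\le |g'|\le\Lambda \mbox{ on } Y.$$
Let $\mathcal H_f$ be the closure of the set of maps
$$\zeta\mapsto f^m(z+t\zeta),\qquad z\in X,\quad m\ge0,\quad
1\le|t(f^m)'(z)|\le\Lambda.$$
Inverse branches along orbits in $X$ are defined on disks of a fixed radius. By the
Koebe theorem, the maps above are therefore univalent and uniformly bounded on a
fixed disk about $0$. On a larger disk they are compositions of such maps with a
bounded iterate of $f$. So $\mathcal H_f$ is a compact family of meromorphic
functions on $\C$. Its elements are called {\it charts}.

A {\it history} for $f$ is a sequence of charts $(\psi^j)_{j\in\Z}$ such that
$$\psi^{j+1}(2\zeta)=f^{\epsilon_j}(\psi^j(\zeta)),\qquad \epsilon_j\in\{0,1\}.$$
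For $j\ge0$ we then have
\begin{equation}\label{e-back}
\psi^0(2^j\zeta)=f^{m_j}(\psi^{-j}(\zeta)),\qquad
2^j/\Lambda\le|(f^{m_j})'(\psi^{-j}(0))|\le 2^j\Lambda,
\end{equation}
where $m_j\le j$ and $m_j\to\infty$. In particular $\psi^0$ has finite order.
For $m=m_j$ put $\psi_{[m]}(\zeta)=\psi^{-j}(2^{-j}\zeta)$, so that
$f^m\circ\psi_{[m]}=\psi^0$. The sequence $(\psi_{[m]}(0))_{m\ge0}$ is the
{\it backward orbit} of the history.

A chart for the pair $(f,g)$ is a map
$\psi(\zeta_1,\zeta_2)=(\psi_1(\zeta_1),\psi_2(\zeta_2))$ with
$\psi_1\in\mathcal H_f$, $\psi_2\in\mathcal H_g$. A history for $(f,g)$ is a pair
of histories. It satisfies $\psi^{j+1}(2\zeta)=F_j(\psi^j(\zeta))$, where
$F_j\in\{{\rm id},f\}\times\{{\rm id},g\}$. A {\it stationary history} is a random
history whose law is invariant under the shift.

\subsection{Slices}
Put $Z=X\times Y$. A {\it blow-up} is a set $t^{-1}(Z-a)$, where $a\in\C^2$ and
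$t={\rm diag}(t_1,t_2)$ satisfies $0<|t_i|\le1$ and
$1/(2\Lambda)\le|t_1/t_2|\le2\Lambda$. For a subspace $E$, the {\it $m$-tube} of
$E$ is the part of the unit ball within distance $2^{-m}$ of $E$. Let $N_E(m)$ be
the largest number of dyadic cubes of side $2^{-m}$ which meet the intersection
of this tube with a blow-up.

\begin{lemma}\label{l-slices}
\begin{enumerate}
\item The limit $s(E)=\lim\frac1m\log_2N_E(m)$ exists, and
$N_E(m)\ge2^{s(E)m}/C$ with an absolute constant $C$.
\item $s(E)\le\dim_\R E$ and $s(E)\le s(\C^2)\le\dim X+\dim Y$.
\item If $s(E)<\sigma$ for all $E$ in a compact family, then there are
$\sigma'<\sigma$ and $C'$ such that $N_E(m)\le C'2^{\sigma'm}$ for all $m$ and
all $E$ in the family.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover an $(m+m')$-tube by cubes of side $2^{-m}$ and magnify each of them. This
gives $N_E(m+m')\le CN_E(m)N_E(m')$, and (1) follows.

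Iterates of $f$ magnify small pieces of $X$ to unit size with bounded distortion
and map them into $X$. Hence $\dim_AX$ equals the box dimension of $X$, which
equals $\dim X$ by \cite[Theorem 3.2]{Fa}. The same holds for $Y$, and (2) follows.

For fixed $m$ we have $N_{E'}(m)\le CN_E(m)$ if $E'$ is close enough to $E$.
Taking $m$ large and using submultiplicativity, we get (3) in a neighborhood of
each $E$. A finite cover finishes the proof.
\end{proof}

\begin{definition}
A subspace $E$ is {\it minimal} if $s(E')<s(E)$ for all proper subspaces
$E'\subset E$. It is {\it admissible} if it does not contain $\C\times\{0\}$ and
is not contained in $\{0\}\times\C$.
\end{definition}

Every subspace contains a minimal one with the same value of $s$. If $E$ is
minimal and $s=s(E)>0$, then by Lemma \ref{l-slices}(3) there is $c_0>0$ such that
\begin{equation}\label{e-gap}
N_{E'}(m)=O(2^{(s-c_0)m})\quad\mbox{uniformly over proper subspaces }E'\subset E.
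\end{equation}

\subsection{Main results}

\begin{theorem}\label{t-main}
Let $f,g$ be non-exceptional rational functions. Assume that $f$ is related
neither to $g$ nor to $\bar g$, and that at least one of $f,g$ is not related to
its own complex conjugate. Let $X,Y$ be hyperbolic sets of $f,g$. Then for every
$C^1$ diffeomorphism $h$ between open subsets of the sphere, and every compact set
$K$ in its domain,
$$\dim_A(h(X\cap K)\cap Y)\le\max\{0,\ \dim X+\dim Y-2\}.$$
In particular, \eqref{e-main} holds.
\end{theorem}

\begin{corollary}\label{c-equiv}
Let $f,g$ be hyperbolic and non-exceptional, with $f$ not related to $\bar f$.
The following are equivalent:
\begin{enumerate}
\item[(I)] $f$ is related to $g$ or to $\bar g$,
\item[(II)] some univalent holomorphic or anti-holomorphic map takes a non-empty
open piece of $J_f$ onto an open piece of $J_g$,
\item[(III)] $\dim(h(J_f)\cap J_g)>\max\{0,\dim J_f+\dim J_g-2\}$ for some local
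$C^1$ diffeomorphism $h$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{c-curve}
Let $f$ be non-exceptional and not related to $\bar f$. For every hyperbolic set
$X$ of $f$ and every regular $C^1$ curve $\gamma$,
$$\dim(X\cap\gamma)\le\max\{0,\ \dim X-1\}.$$
\end{corollary}

\begin{corollary}\label{c-quad}
If $c\notin\R$ and $c'\notin\{0,-2,c,\bar c\}$, then \eqref{e-main} holds for all
hyperbolic sets of $z^2+c$ and $z^2+c'$.
\end{corollary}

\begin{remark}
The bound cannot be lowered: as $h$ runs over similarities, the supremum of
$\dim(h(X)\cap Y)$ is at least $\dim X+\dim Y-2$, see \cite[Chapter 13]{Ma}.
The first assumption of Theorem \ref{t-main} cannot be omitted, by Corollary
\ref{c-equiv}. For the second, take real $c\ne c'$ slightly less than $-2$. The
Julia sets of $z^2+c$ and $z^2+c'$ are Cantor subsets of $\R$ of dimension close
to $1$. Suitable affine images of them meet in positive dimension, while the
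right-hand side of \eqref{e-main} is $0$.

We make no claim about entire Julia sets of non-hyperbolic functions. Nor do we
treat IFS whose maps are not inverse branches of a rational function, since
rationality is essential in Section \ref{s-analysis}.
\end{remark}

\section{Some results in complex analysis}\label{s-analysis}

The goal of this section is Lemma \ref{l-plaque}: the image of an admissible
subspace under a chart remembers the backward orbit, up to countably many choices.

\subsection{Two classical theorems}

\begin{theorem}[Edrei--Fuchs \cite{EF}]\label{t-ef}
If $x$ is meromorphic in $\C$, $\ell$ is a transcendental entire function and
$x\circ\ell$ has finite order, then $x$ has order zero.
\end{theorem}

\begin{theorem}[Wiman--Heins \cite{He}]\label{t-wiman}
If $v$ is a non-constant subharmonic function of order zero in $\C$, then
$\limsup_{r\to\infty}\inf_{|w|=r}v(w)=+\infty$.
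\end{theorem}

For such a continuous $v$, the components of the sets $\{v<t\}$ are therefore
bounded. They are simply connected by the maximum principle.

\subsection{Charts which differ by polynomials}

\begin{lemma}\label{l-poly}
Let $f$ be non-exceptional, let $a\in X$, and let $x$ be meromorphic in $\C$.
Consider all histories for $f$ such that $\psi^0(0)=a$ and $\psi^0=x\circ\ell$
for some polynomial $\ell$. They have only countably many backward orbits.
\end{lemma}

\begin{proof}
Call two such histories equivalent if $\tilde\psi_{[m]}=\psi_{[m]}\circ\chi$ for
all $m$, with one affine map $\chi$. The backward orbit of $\tilde\psi$ is then
determined by $\psi$ and the point $\chi(0)\in(\psi^0)^{-1}(a)$. So each class
gives countably many backward orbits.

Suppose that there are uncountably many classes. Then, for every $k$, there are
infinitely many inequivalent histories whose polynomials have the same degree and
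have leading coefficients as close in ratio as we wish. Since $\mathcal H_f$ is
compact, two of them, $\psi$ and $\tilde\psi$, have the property that
$\psi^{-j}$ and $\tilde\psi^{-j}$ are $1/k$-close for infinitely many $j>0$. We
consider only these $j$. The equation $\ell\circ\chi=\tilde\ell$ has a solution
$\chi(\zeta)=\lambda\zeta+O(1)$, holomorphic near $\infty$, with
$|\lambda-1|<1/k$. Put $\chi_j(\zeta)=2^{-j}\chi(2^j\zeta)$. By \eqref{e-back},
\begin{equation}\label{e-chi}
f^{m_j}\circ\psi^{-j}\circ\chi_j=f^{\tilde m_j}\circ\tilde\psi^{-j}.
\end{equation}
Thus $\sigma=\psi^{-j}\circ\chi_j\circ(\tilde\psi^{-j})^{-1}$ satisfies
$\sigma^*\mu_f\propto\mu_f$ wherever it is defined.

We claim that, for some $k$, $\sigma={\rm id}$ for all large $j$. Otherwise choose
for each $k$ a very large $j$ with $\sigma\ne{\rm id}$. Along a subsequence both
charts converge to the same chart $\psi_*$, and $\chi_j\to{\rm id}$ on
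$\C\setminus\{0\}$. As $J_f$ is perfect, there is a disk which meets $J_f$, avoids
$\psi_*(0)$, and on which these maps $\sigma$ are defined and tend to the identity.
This contradicts Theorem \ref{t-levin}.

So $\psi^{-j}\circ\chi_j=\tilde\psi^{-j}$ for arbitrarily large $j$, and
$m_j=\tilde m_j$ by \eqref{e-chi}. Hence
$\psi_{[m]}\circ\chi=\tilde\psi_{[m]}$ for all $m$. After affine normalizations
in the target, $\psi_{[m]}$ and $\tilde\psi_{[m]}$ tend to the identity locally
uniformly in $\C$. Therefore $\chi$ is affine and the two histories are
equivalent, a contradiction.
\end{proof}

\subsection{Common right factors}

\begin{proposition}\label{p-factor}
Let $f,g$ be non-exceptional and not related, and let $(\psi^j)$ be a stationary
history for $(f,g)$. Fix $\lambda_1,\lambda_2\in\C\setminus\{0\}$, put
$\gamma_j(\zeta)=\psi^j(\lambda_1\zeta,\lambda_2\zeta)$, and let $\Gamma$ be the
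germ of curve parametrized by $\gamma_0$ near $0$. Then almost surely
$\psi^0_1=x\circ\ell$, where $\ell$ is a polynomial and $x$ is a meromorphic
function in $\C$ which depends only on $\Gamma$.
\end{proposition}

\begin{proof}
{\it Step 1: the surfaces $R_j$.}
The irreducible germs of analytic curves in $\PP\times\PP$ form a disconnected
Riemann surface, with the normalizations of the germs as local coordinates. Every
non-constant holomorphic map from a connected Riemann surface to $\PP\times\PP$
lifts to it. Let $\ell_j:\C\to R_j$ be the lift of $\gamma_j$, where $R_j$ is a
connected component, and let $(x_j,y_j):R_j\to\PP\times\PP$ be the projection.
The surface $R_0$ depends only on $\Gamma$. The map $F_j$ lifts to
$\varphi_j:R_j\to R_{j+1}$, whose fibers have at most $\deg f\deg g$ points, and
$$\gamma_j=(x_j,y_j)\circ\ell_j,\qquad
\ell_{j+1}(2\zeta)=\varphi_j(\ell_j(\zeta)).$$
Since $\ell_j$ is not constant, $R_j$ is compact or is isomorphic to $\C$ or $\C^*$.

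{\it Step 2: no $R_j$ is compact.}
By shifting, it is enough to consider $R_0$. If it is compact, then
$x_0^*\mu_f/\deg x_0-y_0^*\mu_g/\deg y_0$ is the Laplacian of a bounded function.
Pull it back by $\zeta\mapsto\ell_0(2^j\zeta)$. By \eqref{e-back}, the measures
$$A_j\,(\psi_1^{-j}(\lambda_1\,\cdot))^*\mu_f
-B_j\,(\psi_2^{-j}(\lambda_2\,\cdot))^*\mu_g$$
have uniformly bounded potentials, for some $A_j,B_j\to+\infty$. Divide by
$A_j+B_j$ and pass to a subsequence along which the charts and the coefficients
converge. We get two charts which pull $\mu_f$ and $\mu_g$ back to proportional
non-zero measures. By Theorem \ref{t-jx}, $f$ and $g$ are related, which is
excluded.

{\it Step 3: potentials.}
Let $x$ be the lift of $x_0$ to the universal cover $\C$ of $R_0$. Then
$\psi_1^0=x\circ\ell$ with $\ell$ entire. If $R_0\cong\C^*$, then $x$ is periodic,
so it has positive order, and $\ell$ is a polynomial by Theorem \ref{t-ef}. It
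remains to show that the event
$$\mathcal T=\{R_0\cong\C\mbox{ and }\ell_0\mbox{ is transcendental}\}$$
has probability zero. Suppose that it does not.

If $R_j\cong\C$, then $R_{j+1}\cong\C$ and $\varphi_j$ is a polynomial, by Picard's
theorem. So $\mathcal T$ is forward invariant under the shift, hence invariant up
to a null set. On $\mathcal T$ we identify every $R_j$ with $\C$ so that
$\ell_j(0)=0$, $\ell_j'(0)=1$. Then $\varphi_j(0)=0$. The triple
$(x_j,y_j,\ell_j)$ is the unique normalized factorization of $\gamma_j$ in which
$(x_j,y_j)$ is injective off a countable set. Hence it is a Borel function of the
history, by the Lusin--Souslin theorem.

By Theorem \ref{t-ef}, $x_j$ and $y_j$ have order zero. Put $\alpha_j=x_j^*\mu_f$,
$\beta_j=y_j^*\mu_g$, and
$$u_j(w)=\int\log|1-w/a|\,d\alpha_j(a),\qquad
v_j(w)=\int\log|1-w/a|\,d\beta_j(a).$$
These are continuous non-constant subharmonic functions of order zero which vanish
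at $0$. Let $\Phi_n=\varphi_{n-1}\circ\dots\circ\varphi_0$. We have
$\Phi_n^*\beta_n=\Delta_n\beta_0$, where $\Delta_n\to\infty$ is a power of
$\deg g$. A harmonic difference of two subharmonic functions of order zero is
constant, so
\begin{equation}\label{e-pot}
v_n\circ\Phi_n=\Delta_nv_0.
\end{equation}
Similar formulas hold for $\alpha_n$ and $u_n$. We write $u,v,\alpha,\beta$ when
the index is $0$.

If all $\varphi_j$ were affine, $\ell_0$ would be injective, since all $\ell_{-j}$
are injective on a fixed disk. So some $\varphi_j$ has degree at least $2$. Call
$j$ {\it good} if
\begin{itemize}
\item $\deg\varphi_j\ge2$,
\item the component of $\{v_j<C_1\}$ containing $0$ contains all zeros and critical
points of $\varphi_j$, and $v_j>-C_2$ on this component.
\end{itemize}
By Poincar\'e recurrence, for almost every history in $\mathcal T$ there are
$C_1,C_2$ for which infinitely many $j>0$ are good. The same is true with $u_j$ in
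place of $v_j$. Fix such a history.

{\it Step 4: $u$ is an affine function of $v$ on $\{v>0\}$.}
Fix $t>0$. Let $\Omega_n$ be the component of $\{v_n<t\Delta_n\}$ containing $0$,
and let $\Omega=\Omega_0$. By \eqref{e-pot}, $\Phi_n:\Omega\to\Omega_n$ is proper.
Its degree $D_n$ tends to $\infty$, because $\varphi_j$ has full degree on
$\Omega_j$ for all large good $j$.

Let $b_n$ be the composition of $\Phi_n|_\Omega$ with a Riemann map of $\Omega_n$
fixing $0$. Then $-\log|b_n|$ is the sum of the Green functions of $\Omega$ with
poles at the zeros of $\Phi_n$. By \eqref{e-pot} these zeros lie in the compact set
$\Omega\cap\{v\le0\}$. Its complement $W$ in $\Omega$ is connected, by the maximum
principle. Along a subsequence, $D_n^{-1}\log|b_n|$ converges on $W$ to a negative
harmonic function $G$ which tends to $0$ at $\partial\Omega$. So $G$ is not constant.

Near a point of $W$ where $\nabla G\ne0$, suitable branches
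$L_n=D_n^{-1}\log b_n$ converge to a univalent function with real part $G$. The maps
$$\tau_n=L_n^{-1}\circ(L_n+2\pi i/D_n)$$
differ from the identity, tend to it, and satisfy $\Phi_n\circ\tau_n=\Phi_n$.
Hence they preserve $\alpha,\beta,u$ and $v$. Apply Theorem \ref{t-levin} to
$x_0\circ\tau_n\circ x_0^{-1}$ and $y_0\circ\tau_n\circ y_0^{-1}$, away from the
critical points of $x_0,y_0$. As the supports of $\alpha,\beta$ are perfect, we
see that they do not meet $W$. So $u$ and $v$ are harmonic in $W$.

Iterates of $\tau_n$ approximate the flow along the level lines of $G$. Thus $u$
and $v$ are locally constant on these lines. Being harmonic, they are affine
functions of $G$, locally and hence on all of $W$. Since $v$ is not constant on
$W$, we get $u=\theta v+\theta'$ there. Letting $t\to\infty$, we obtain
\begin{equation}\label{e-affine}
u=\theta v+\theta'\quad\mbox{on }\{v>0\}.
\end{equation}
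This set contains arbitrarily large circles, on which $\max u\to\infty$. So
$\theta>0$, and $\{u>0\}$ meets $\{v>0\}$.

{\it Step 5: $v\ge0$.}
Suppose that $v(w)<0$, and let $K_n$ be the component of $\{v_n<0\}$ containing
$\Phi_n(w)$. Since $v=0$ on $\partial K_0$, we have $\beta(K_0)>0$. Choose $t$ so
that $K_0\subset\Omega$, and let $e_n$ be the degree of the proper map
$\Phi_n:K_0\to K_n$. Then
$$\beta(K_0)=\frac{e_n}{\Delta_n}\beta_n(K_n)\le
\frac{e_n}{\Delta_n}\beta_n(\Omega_n)=\frac{e_n}{D_n}\beta(\Omega).$$
The ratio $e_n/D_n$ is the product of the numbers
$\deg(\varphi_j|_{K_j})/\deg(\varphi_j|_{\Omega_j})$, $0\le j<n$. Each of them is
either $1$ or at most $1-1/(\deg f\deg g)$. So they equal $1$ for all large $j$.
For large good $j$, the simply connected domain $K_j$ therefore contains a critical
point of $\varphi_j$. It follows that $v_j>-C_2$ on $K_j$. But
$v_j(\Phi_j(w))=\Delta_jv(w)\to-\infty$, a contradiction.

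{\it Step 6: conclusion.}
By symmetry, $u\ge0$ and $v$ is an affine function of $u$ on $\{u>0\}$. Comparing
with \eqref{e-affine} on the common part, we see that this function is
$(u-\theta')/\theta$. At a boundary point of $\{v>0\}$ we get $\theta'=u\ge0$, and
at a boundary point of $\{u>0\}$ we get $-\theta'/\theta=v\ge0$. Hence $\theta'=0$,
the two sets coincide, and $u=\theta v$ everywhere. So
$x_0^*\mu_f\propto y_0^*\mu_g$. Theorem \ref{t-jx}, applied to $y_0\circ x_0^{-1}$
near $x_0(0)\in J_f$, shows that $f$ and $g$ are related. This contradiction proves
the proposition.
\end{proof}

\subsection{Images of subspaces}
From now on, until the proofs of the corollaries, we assume:
\begin{equation}\label{e-H}
f,g\mbox{ are non-exceptional, and }f\mbox{ is related to none of }\bar f,\ g,\ \bar g.
\end{equation}

\begin{lemma}\label{l-plaque}
Let $E$ be admissible, let $(\psi^j)$ be a stationary history for $(f,g)$, and let
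$S$ be the image under $\psi^0$ of the germ of $E$ at $0$. Almost surely, the
backward orbit of $(\psi_1^j)$ belongs to a countable set which depends only on
$S$ and $D\psi^0(0)$.
\end{lemma}

\begin{proof}
We drop the index $0$. For a chart $\psi$ of $f$, the map
$\psi^*(\zeta)=\overline{\psi(\bar\zeta)}$ is a chart of $\bar f$. The projection
of $E$ to the first factor is non-zero, so there are three cases.

(a) The projection is a line $\R\lambda$. Then $S$ determines the real curve germ
$\psi_1(\R\lambda)$. It therefore determines the unique complex curve germ
$\Gamma$ containing the points $(z,\bar z)$ with $z$ on this curve. But $\Gamma$
is parametrized by $(\psi_1(\lambda\zeta),\psi_1^*(\bar\lambda\zeta))$. Apply
Proposition \ref{p-factor} to $(f,\bar f)$, and then Lemma \ref{l-poly}.

(b) $E$ is the graph of $\zeta_2=a\zeta_1+b\bar\zeta_1$, with $(a,b)\ne(0,0)$. If
$b=0$, apply Proposition \ref{p-factor} to $(f,g)$. If $a=0$, conjugate the second
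coordinate and apply it to $(f,\bar g)$. In both cases Lemma \ref{l-poly} finishes
the proof. If $ab\ne0$, put $k=\psi_1^{-1}$. Then $S$ is the graph of
$\psi_2(ak+b\bar k)$, whose Beltrami coefficient is $b\overline{k'}/(ak')$. So $S$
determines $k'$ up to a real factor, and $\psi_1'(0)$ fixes this factor. Thus
$\psi_1$ is determined, and Lemma \ref{l-poly} applies with $x=\psi_1$.

(c) $E=\{{\rm Re}(a\zeta_1+b\zeta_2)=0\}$ with $ab\ne0$. The only complex curve
germ in $E$ through $0$ is that of $\{a\zeta_1+b\zeta_2=0\}$. So $S$ determines its
image $\Gamma$. Apply Proposition \ref{p-factor} to $(f,g)$, and then Lemma
\ref{l-poly}.
\end{proof}

\section{Proofs of the main results}

In Subsections \ref{ss-two} and \ref{ss-key}, $E\ne\C^2$ is a minimal subspace with
$s=s(E)>0$, and $\pi$ is the orthogonal projection to $E^\perp$. We write points as
$\zeta=U+V$ with $U\in E$, $V=\pi\zeta$. Dyadic cubes for $\zeta$ are taken in
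coordinates adapted to $E\oplus E^\perp$, so that $[\zeta]_a=([U]_a,[V]_a)$.

\subsection{Two close directions}\label{ss-two}

\begin{lemma}\label{l-two}
Suppose that for arbitrarily large $n$ there are
\begin{itemize}
\item integers $\kappa,w$ with $n\le\kappa\le w-2n$ and $w=O(n)$,
\item a linear map $Q:E\to E^\perp$ with $2^{-\kappa}\le\|Q\|\le2^{1-\kappa}$,
\item a random point $\zeta=U+V$ of a blow-up, with $|\zeta|=O(1)$,
\end{itemize}
such that, with $V'=V+QU$ and uniformly in $0\le a\le b\le w$,
\begin{equation}\label{e-profile}
H([\zeta]_a\,|\,[V]_b)=sa+o(n),\qquad H([\zeta]_a\,|\,[V']_b)=sa+o(n).
\end{equation}
Then $s(E+\R v)\ge s+1$ for some unit vector $v\in E^\perp$.
\end{lemma}

\begin{proof}
By Lemma \ref{l-slices}(3), it is enough to find, for every $r$, a unit vector
$v\in E^\perp$ with $\log_2N_{E+\R v}(r)\ge(s+1)r-O(1)$, the constant being
independent of $r$. Given $r$, we choose large integers $p,m_0,m$ and a small
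$\delta>0$, in this order, and then let $n\to\infty$. For $p+r\le j\le n-m$ put
$\mathcal D_j=([V]_\kappa,[U]_j)$. We pick $j$ uniformly at random and then pick an
atom of $\mathcal D_j$ according to its probability.

{\it Step 1: independence.}
By \eqref{e-profile},
$$I([U]_n;[V]_w\,|\,[V]_\kappa)
=H([\zeta]_n|[V]_\kappa)-H([\zeta]_n|[V]_w)=o(n).$$
The same holds with $[V']_w$ in place of $[V]_w$, because $[V]_\kappa$ and
$[V']_\kappa$ nearly determine each other. By the chain rule, the averages over $j$
of $I([U]_{j+m};[V]_w|\mathcal D_j)$ and $I([U]_{j+m};[V']_w|\mathcal D_j)$ are
$o(1)$.

In a given atom, call a value of $[U]_{j+m}$ {\it good} if conditioning on it
changes the laws of $[V]_w$ and $[V']_w$ by at most $\delta$ in total variation.
By Pinsker's inequality, with probability $1-o(1)$ the atom satisfies:

(a) good cubes carry at least half of its mass.

{\it Step 2: general position.}
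By \eqref{e-profile}, the average of $H([U]_{j+m_0}|\mathcal D_j)$ is $sm_0+o(1)$.
In every atom, the entropy of $[U]_{j+m_0}$ is at most
$\log_2N_E(m_0)+O(1)=sm_0+o(m_0)$. By \eqref{e-gap}, it is at most
$(s-c_0/2)m_0+o(m_0)$ unless the atom satisfies:

(b) the $2^{-j-m_0}$-neighborhood of each affine hyperplane of $E$ contains $U$
with conditional probability less than $1/2$.

So if $m_0$ and then $n$ are large, (a) and (b) hold with probability at least
$1-1/r$.

{\it Step 3: almost invariance.}
Fix an atom satisfying (a) and (b), and put $t=\kappa+j-p$. Let $\eta,\eta'$ be the
conditional laws of $V,V'$, convolved with the uniform measure on a cube of side
$2^{-t}$ in $E^\perp$. For $z\in E^\perp$ let $\omega(z)$ be the total variation
distance between $\eta$ and its translate by $z$. The function $\omega$ is even and
subadditive, and $\omega(z)=O(2^t|z|)$.

On a good cube containing a point $u$ we have $V'=V+Qu+O(2^{-\kappa-j-m})$. Since
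$w-t\ge n$, the translate of $\eta$ by $Qu$ is within $O(\delta+2^{-m})$ of $\eta'$.
Hence
$$\omega(Q(u-u'))=O(\delta+2^{-m})\quad\mbox{for $u,u'$ in good cubes.}$$
By (a) and (b), good cubes contain points $u_0,\dots,u_l$, $l=\dim_\R E\le3$, each
at distance at least $2^{-j-m_0}$ from the affine span of the preceding ones. Their
mutual distances are $O(2^{-j})$.

Choose a unit vector $e\in E$ with $|Qe|=\|Q\|$, and put $v=Qe/|Qe|$. If
$|\theta|\le2^{r-t}$, then $\theta v=Q(\theta'e)$ with $|\theta'|\le2^{r+p-j}$. We
can write
$$\theta'e=\sum_i n_i(u_i-u_0)+O(2^{-j}),\qquad n_i\in\Z,\quad
n_i=O(2^{r+p+3m_0}).$$
Therefore, for a suitable choice of $p$, $m$ and $\delta$,
$$\omega(\theta v)=O\big(2^{r+p+3m_0}(\delta+2^{-m})+2^{-p}\big)\le1/r.$$

{\it Step 4: a heavy tube.}
Put $a=t-r$, and let $P$ be the projection of $V$ to $(E+\R v)^\perp$. Consider
$H([V]_t\,|\,[V]_a,[P]_t)$ as a functional of the law of $V$. It is concave, and it
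is at least $r-O(1)$ for the uniform measure on a segment of length $2^{r-t}$
parallel to $v$. So it is at least $r-O(1)$ for the convolution of $\eta$ with such
a measure. This convolution is $1/r$-close to $\eta$ by Step 3. The functional takes
values in $[0,3r]$, so it changes by $O(1)$ under such a perturbation. Removing the
smoothing at scale $2^{-t}$ costs another $O(1)$. Thus, on average over $j$,
$$H([V]_t\,|\,[V]_a,[P]_t,\mathcal D_j)\ge r-O(1).$$
Since $a\ge\kappa$, the cube $[\zeta]_a$ determines $[V]_a$ and $\mathcal D_j$.
Also, $[V]_t$ nearly determines $[P]_t$. So, on average,
$$H([P]_t\,|\,[\zeta]_a)\le H([P]_t\,|\,[V]_a,\mathcal D_j)
\le H([V]_t\,|\,[V]_a)-r+O(1).$$
Consequently, on average,
\begin{align*}
H([\zeta]_t\,|\,[\zeta]_a,[P]_t)
&\ge H([\zeta]_t|[\zeta]_a)-H([V]_t|[V]_a)+r-O(1)\\
&=H([\zeta]_t|[V]_t)-H([\zeta]_a|[V]_a)+r-O(1).
\end{align*}
The sum over $j$ of the last difference of entropies telescopes, and its average is
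$sr+o(1)$ by \eqref{e-profile}. The left-hand side is at most
$\log_2N_{E+\R v}(r)+O(1)$. This is the required estimate.
\end{proof}

\subsection{Theorem \ref{t-main}: the key lemma}\label{ss-key}

\begin{lemma}\label{l-key}
Assume \eqref{e-H}. If $E$ is admissible and minimal, and $s=s(E)>0$, then
$s(E+\R v)\ge s+1$ for some unit vector $v\in E^\perp$.
\end{lemma}

\begin{proof}
{\it Step 1: finite data of a chart.}
For a chart $\psi$ put $q=\psi(0)\in Z$, $c=D\psi(0)$, and
$\Theta(z)=D(\psi^{-1})(z)$. The diagonal matrix $\Theta$ is holomorphic on a ball
of fixed radius about $q$, with uniform bounds on $\Theta^{\pm1}$.

Fix an integer $k\ge3$, on which the constants below may depend. For large $T$, let
$z_T$ be the center of $[q]_T$. Let $W_T$ consist of $z_T$ and the Taylor
coefficients of degree less than $k$ of $z\mapsto\Theta(z_T+2^{-T}z)$, rounded to
the precision $2^{-kT}$. Thus $W_T$ records $\Theta$ up to an error $O(2^{-kT})$ at
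distance $O(2^{-T})$ from $q$. Let $\hat\Theta$ be the recorded value of
$\Theta(z_T)$, and put
$$\zeta=2^T\hat\Theta\,(q-z_T)=U+V.$$
Once $W_T$ is given, $\zeta$ lies in a bounded part of a fixed blow-up.

{\it Step 2: a stationary history.}
We construct a stationary history whose chart $\psi=\psi^0$ satisfies, for every $k$
and all large $T$,
\begin{equation}\label{e-fiber}
H([\zeta]_T\,|\,[V]_T,W_T)\ge sT-O(1).
\end{equation}
By Lemma \ref{l-slices}(1), for every $M$ some blow-up $t^{-1}(Z-a)$ contains at
least $2^{sM}/C$ points of the $M$-tube which lie in distinct cubes of side $2^{-M}$.
Let $\xi$ be uniformly distributed on these points, and let $(z_1,z_2)=a+t\xi\in Z$.
For $j\ge1$ let $m_j$ be the least integer with
$2^{-j}|t_1(f^{m_j})'(z_1)|\ge1$. Define $n_j$ in the same way for $g$. The charts
$$\psi^j(\cdot)=(f^{m_j},g^{n_j})\big(a+t\xi+2^{-j}t\,\cdot\big),\qquad j\ge1,$$
satisfy the recursion of a history. Let $J$ be uniform on $\{1,\dots,M\}$ and
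independent of $\xi$. As $M\to\infty$ along a subsequence, $(\psi^{J+i})_i$
converges in law to a stationary history.

For fixed $T$, telescoping gives
$$H([\xi]_{J+2T}\,|\,J,[\xi]_{J+T})\ge sT-o(1)\quad(M\to\infty).$$
Suppose that $J$ and $[\xi]_{J+T}$ are given and $J+2T\le M$. By bounded distortion,
$(m_J,n_J)$ takes boundedly many values. For each of them the function $\Theta$ of
the chart $\psi^J$ is fixed, so $W_T$ takes boundedly many values. For each of those,
$$\zeta=2^{J+T}\xi+{\rm const}+O(2^{-T}).$$
Since $\xi$ lies in the $M$-tube, $[V]_T$ takes boundedly many values, while
$[\zeta]_T$ nearly determines $[\xi]_{J+2T}$. So $\psi^J$ satisfies \eqref{e-fiber}.

If two charts are close enough, the pairs $(W_T,[V]_T)$ attached to them nearly
determine each other, and so do the pairs $(W_T,[\zeta]_T)$. Hence \eqref{e-fiber}
passes to the limit with a further loss of $O(1)$.

{\it Step 3: consequences of stationarity.}
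Write $q^j,c^j$ for the data of $\psi^j$, and $x^j$ for the first coordinate of
$q^j$. We omit the index $j=0$. Let $F=F_{j-1}\circ\dots\circ F_0$. By bounded
distortion, $[q]_j$ nearly determines $F$. When $[q]_j$ is given, $[q]_{j+T}$ and
$[q^j]_T$ nearly determine each other. The same is true for the first coordinate
alone. So by subadditivity the limits
$$d=\lim H([q]_T)/T,\qquad d_1=\lim H([x]_T)/T$$
exist. When $W_T$, $[V]_T$ and $[x]_{2T}$ are given, $\zeta$ lies within $O(2^{-T})$
of a translate of $E\cap(\{0\}\times\C)$, a proper subspace of $E$. Thus
\eqref{e-fiber} and \eqref{e-gap} give $d_1\ge c_0>0$.

Near $q$ we have $\Theta^j(F(z))=2^j\Theta(z)DF(z)^{-1}$. Hence $W_T$ and
$[q]_{T+j}$ nearly determine the variable $W_T$ of $\psi^j$. By stationarity,
$$H([q]_{T+j+l}\,|\,[q]_{T+j},W_T)\le H([q]_{T+l}\,|\,W_T)+O(1).$$
Sum this over $j=0,l,\dots,(i-1)l$, divide by $i$ and let $i\to\infty$. We get
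\begin{equation}\label{e-full}
H([q]_{T+l}\,|\,W_T)\ge dl-O(1)\qquad(l\ge1).
\end{equation}

Next, $([q^{-l}]_l,[q]_T,[c]_T)$ and $([q^{-l}]_{T+l},[c^{-l}]_T)$ nearly determine
each other, and $W_T$ nearly determines $[c]_T$. So by stationarity and
\eqref{e-full},
$$H([q^{-l}]_l\,|\,[q]_T,[c]_T)=H([q]_{T+l}\,|\,[q]_T,[c]_T)+O(1)\ge dl-O(1).$$
Let $T\to\infty$ and subtract $H([q]_l|[x]_l)=(d-d_1)l+o(l)$. This gives
\begin{equation}\label{e-past}
H([x^{-l}]_l\,|\,q,c)\ge d_1l-o(l).
\end{equation}
By \eqref{e-back}, the backward orbit of $(\psi_1^j)$ nearly determines $x^{-l}$.
If its conditional law given $(q,c)$ were almost surely purely atomic, the left-hand
side of \eqref{e-past} would be $o(l)$, by dominated convergence. So Lemma
\ref{l-plaque} shows that {\it the germ $S=\psi(E)$ is not almost surely a function
of $(q,c)$}.

{\it Step 4: a pair of charts.}
For two charts $\psi,\psi'$ with nearby base points put
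$$A(z)=\pi\,\Theta'(z)\Theta(z)^{-1}|_E\in{\rm Hom}_\R(E,E^\perp).$$
(Primes now refer to the second chart.) Fix orthonormal bases of $E$ and $E^\perp$.
For a basis vector $e\in E$, let $\partial_e$ be the derivative along the vector
field $\Theta(z)^{-1}e$. Let $a_i$ be the largest modulus of an entry of the matrices
$\partial_{e_1}\cdots\partial_{e_i}A(q)$. If $q=q'$ and all $a_i$ vanish, then $A=0$
on $S$ by analyticity, and so $S=S'$.

Take two copies of $\psi$ which are conditionally independent given $(q,c)$. By
Step 3 they have $S\ne S'$ with positive probability. So there are $k_0\ge1$ and
$\delta>0$ such that
\begin{equation}\label{e-distinct}
{\bf P}\Big(\max_{i\le k_0}a_i>\delta\Big)>\delta.
\end{equation}
For large $n$ put
$$k=k_0+3,\qquad \nu_i=20^{k_0-i}n\quad(0\le i\le k_0),\qquad N=8\nu_0.$$
From now on, $\psi,\psi'$ are two copies which are conditionally independent given
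$\mathcal C=([q]_N,[c]_n)$. By martingale convergence, their joint law tends to the
previous one as $n\to\infty$. The event in \eqref{e-distinct} is open, so
\eqref{e-distinct} still holds for large $n$.

Let $n\le T\le N/2$, and write $W=W_T$, $W'=W'_T$,
$\mathcal C_0=([q]_T,[c]_n)$. The variable $\mathcal C_0$ is a function of
$\mathcal C$ and is nearly determined by $W$. By conditional independence and
\eqref{e-full},
\begin{align*}
I([q]_N;W'\,|\,W)&\le I(\mathcal C,W;W'\,|\,\mathcal C_0)+O(1)
=I([q]_N;W\,|\,\mathcal C_0)+O(1)\\
&\le H([q]_N|[q]_T)-H([q]_N|W)+O(1)=o(n).
\end{align*}
Since $([q]_N,W)$ nearly determines $[\zeta]_T$, we deduce from \eqref{e-fiber} that
\begin{equation}\label{e-pair}
H([\zeta]_T\,|\,[V]_T,W,W')\ge sT-o(n).
\end{equation}
By symmetry, and because $|q-q'|=O(2^{-2T})$, the same holds with $\zeta,V$ replaced
by $\zeta'=2^T\hat\Theta'(q-z_T)$ and $\pi\zeta'$.

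{\it Step 5: the angle is not too small.}
We claim that, for each $i<k_0$, the event
$$\mathcal E_i=\{a_i<2^{-\nu_i},\ a_{i+1}\ge2^{-\nu_{i+1}}\}$$
has probability $o(1)$. Put $\nu=\nu_{i+1}$ and $T=10\nu$. On $\mathcal E_i$, some
entry $B$ of an $i$-th derivative of $A$ satisfies $|B(q)|<2^{-2T}$ and
$|\partial_eB(q)|\ge2^{-\nu}$ for some $e$. There are boundedly many choices of $B$.
For each of them, Taylor's formula and the choice of $k$ give
$$B(q)=B_0+2^{-T}b(\zeta)+O(2^{-2T}),\qquad b(e)=\partial_eB(q)+O(2^{-T}),$$
where the number $B_0$ and the bounded real linear form $b$ are functions of $(W,W')$.

So, when $W,W',[V]_T$ and the choice of $B$ are given, $U$ lies within
$O(2^{\nu-T})$ of an affine hyperplane of $E$. By \eqref{e-gap}, $[\zeta]_T$ then
takes at most $2^{(s-c_0)(T-\nu)+s\nu+o(n)}$ values. Outside $\mathcal E_i$ it takes
at most $2^{sT+o(n)}$ values. Hence the entropy in \eqref{e-pair} is at most
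$sT-9c_0\nu\,{\bf P}(\mathcal E_i)+o(n)$, and the claim follows.

On the event in \eqref{e-distinct}, either $a_0\ge2^{-\nu_0}$ or some $\mathcal E_i$
occurs. So $a_0\ge2^{-\nu_0}$ with probability at least $\delta/2$.

{\it Step 6: conclusion.}
Take $T=4\nu_0$. Since $[c]_n=[c']_n$, the matrix $D=\hat\Theta'\hat\Theta^{-1}$
equals ${\rm Id}+O(2^{-n})$. We have $\zeta'=D\zeta$ and
$\pi D|_E=A(q)+O(2^{-T})$. With $G=\pi D|_{E^\perp}$,
$$V':=G^{-1}\pi\zeta'=V+QU,\qquad Q=G^{-1}\pi D|_E.$$
The map $Q$ is a function of $(W,W')$. By Step 5, with probability at least
$\delta/2$,
\begin{equation}\label{e-angle}
2^{-\nu_0-O(1)}\le\|Q\|\le2^{-n+O(1)}.
\end{equation}

For every value of $(W,W')$, both $\zeta$ and $\zeta'$ lie in blow-ups. So their
conditional laws satisfy
\begin{equation}\label{e-upper}
H([\zeta]_b\,|\,[\zeta]_a,[V]_b)\le s(b-a)+o(n)\qquad(0\le a\le b\le T),
\end{equation}
and likewise with $V'$ in place of $V$. By \eqref{e-pair} and Markov's inequality,
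there is a value of $(W,W')$ for which \eqref{e-angle} holds and both
$H([\zeta]_T|[V]_T)$ and $H([\zeta]_T|[V']_T)$ are at least $sT-o(n)$. For this
conditional law and $a\le b\le T$, \eqref{e-upper} yields
$$sa-o(n)\le H([\zeta]_a|[V]_T)\le H([\zeta]_a|[V]_b)\le H([\zeta]_a|[V]_a)
\le sa+o(n),$$
and the same holds for $V'$. Thus Lemma \ref{l-two} applies, with $w=T$ and with
$\lfloor n/2\rfloor$ in place of $n$.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}
Exchanging $f$ and $g$ if necessary, we may assume \eqref{e-H}. Put
$\sigma_0=\max\{0,\dim X+\dim Y-2\}$. We first show that $s(E_0)\le\sigma_0$ whenever
$E_0$ is the graph of an invertible real linear map of $\C$. We may assume that
$s(E_0)>0$.

Choose a minimal $E_1\subset E_0$ with $s(E_1)=s(E_0)$. It is non-zero and meets
neither coordinate axis outside $0$, so it is admissible. Lemma \ref{l-key} gives
$E_1'=E_1+\R v$ with $s(E_1')\ge s(E_0)+1>1$. Choose a minimal $E_2\subset E_1'$ with
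$s(E_2)=s(E_1')$. Then $\dim_\R E_2\ge2$.

The subspace $E_1'$ contains neither $\C\times\{0\}$ nor $\{0\}\times\C$. Indeed,
$E_1$ meets each of them only at $0$, and it has codimension one in $E_1'$. So $E_2$
is admissible. Applying Lemma \ref{l-key} once more, we get
$$s(E_0)+2\le s(E_2)+1\le s(\C^2)\le\dim X+\dim Y,$$
as claimed.

Now let $\Sigma$ be the set of points $(z,h(z))\in Z$ with $z\in K$. It is
bi-Lipschitz equivalent to $h(X\cap K)\cap Y$. The tangent planes of the graph of $h$
at the points of $\Sigma$ form a compact family of subspaces $E_0$ as above. Fix
$\sigma>\sigma_0$. By Lemma \ref{l-slices}(3), $N_{E_0}(m)=O(2^{\sigma m})$ on this
family. For fixed $m$ and all small $\rho$, in every ball of radius $\rho$ centered on
$\Sigma$ the graph stays within $2^{-m}\rho$ of its tangent plane. So the part of
$\Sigma$ in this ball is covered by $C2^{\sigma m}$ balls of radius $2^{-m}\rho$
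centered on $\Sigma$, with $C$ independent of $m$. Iterating, we get
$\dim_A\Sigma\le\sigma+(\log_2C)/m$. Let $m\to\infty$ and $\sigma\to\sigma_0$. \qed

\subsection{Proof of Corollaries \ref{c-equiv}--\ref{c-quad}}
{\it Corollary \ref{c-equiv}.}
The implication (III)$\Rightarrow$(I) is Theorem \ref{t-main}. If $f$ is related to
$g$, then some $(f^a,g^b)$ has an invariant curve which is not horizontal or vertical.
It induces a self-map of the normalization of this curve, whose Julia set is the
preimage of $J_f$ under the first projection and of $J_g$ under the second. This gives
(II), and the case of $\bar g$ follows by complex conjugation. Finally, every non-empty
open piece of a hyperbolic Julia set has full dimension, and this dimension lies in
$(0,2)$. So (II) implies (III).

{\it Corollary \ref{c-curve}.}
Let $p\ge3$ be a prime which does not divide $\deg f$, and let
$g(z)=z^{p-1}(2z-1)/(2-z)$. This Blaschke product is hyperbolic and its Julia set is the
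unit circle. It is not exceptional, because its attracting fixed point $0$ is not totally
invariant. By the choice of $p$, $f$ is not related to $g=\bar g$. Locally, $\gamma$ is
mapped onto an arc of the circle by a $C^1$ diffeomorphism. Apply Theorem \ref{t-main}
with $Y=J_g$.

{\it Corollary \ref{c-quad}.}
The polynomial $z^2+c$ is exceptional only for $c=0,-2$, and its complex conjugate is
$z^2+\bar c$. Two non-exceptional polynomials $z^2+c$ and $z^2+c'$ are related only if
$c=c'$, see \cite{GNY} and \cite[Chapter 3]{FG}. So Theorem \ref{t-main} applies. \qed

\end{document}
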